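# Compressible nematic flow below the exponent 3/2: existence for γ > 9/8, non-uniqueness for γ < 11/10

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin, Lai and Wang constructed global finite energy weak solutions of the compressible nematic liquid crystal flow in a bounded three-dimensional domain for adiabatic exponent $\gamma>3/2$. We prove their theorem for every $\gamma>9/8$. For $1<\gamma<11/10$ and constant director, we construct infinitely many global finite energy weak solutions for a dense set of data. We also show that the compactness theorem valid for $\gamma>9/8$ is false in that range.

## 1. Results

Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain, and let $a>0$, $\mu>0$, $\mu+\lambda\ge0$. Put
$$\mathbb S(u)=\mu(\nabla u+\nabla u^{T})+\lambda\operatorname{div}u\,\mathbb I,\qquad \mathbb E(d)=\nabla d\odot\nabla d-\tfrac12|\nabla d|^2\mathbb I .$$
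We study
$$\begin{cases}\partial_t\rho+\operatorname{div}(\rho u)=0,\\ \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+a\nabla\rho^\gamma=\operatorname{div}\mathbb S(u)-\operatorname{div}\mathbb E(d),\\ \partial_td+u\cdot\nabla d=\Delta d+|\nabla d|^2d,\qquad |d|=1,\end{cases}\tag{1.1}$$
with $(\rho,\rho u,d)|_{t=0}=(\rho_0,m_0,d_0)$ and $(u,d)=(0,d_0)$ on $\partial\Omega$. Write $m=\rho u$, $q=2\gamma/(\gamma+1)$, and
$$E=\int_\Omega\Big(\tfrac12\rho|u|^2+\frac{a\rho^\gamma}{\gamma-1}+\tfrac12|\nabla d|^2\Big),$$
$$D=\int_\Omega\big(\mu|\nabla u|^2+(\mu+\lambda)|\operatorname{div}u|^2+|\Delta d+|\nabla d|^2d|^2\big).$$

A *weak solution* has $\rho\ge0$, $E\in L^\infty_t$ and $D\in L^1_t$. It satisfies (1.1) in distributions and the boundary conditions as traces. The triple $(\rho,m,d)$ is weakly continuous in $L^\gamma\times L^q\times L^2$ and takes the initial data. It is also *renormalized*: after extending $(\rho,u)$ by zero outside $\Omega$ and by $(\rho_0,0)$ for $t<0$,
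$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)=(b(\rho)-\rho b'(\rho))\operatorname{div}u\tag{1.2}$$
holds for $b(z)=z$ and for all $b\in C^1[0,\infty)$ that are constant for large $z$.

As in [LLW], a *finite energy weak solution* satisfies in addition
$$E(t)+\int_0^tD\le E(0)\quad\text{for a.e. }t,\tag{1.3}$$
where $E(0)$ is the energy of the data.

### Previous results

Lin, Lai and Wang [LLW] proved global existence for $\gamma>3/2$ when $d_0$ lies in a hemisphere. I know of no improvement of this range for (1.1).

For constant $d$, system (1.1) is the compressible Navier–Stokes system. For that system, existence is due to:

- Lions [Li], for $\gamma\ge9/5$;
- Feireisl, Novotný and Petzeltová [FNP], for $\gamma>3/2$;
- Hong, Peng and Zhu [HPZ], for $\gamma>4/3$ on the torus, with an extension to bounded domains stated in a remark;
- Liu and Zhang [LZ], for $\gamma>9/8$ on $\mathbb R^3$.

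The last two papers date from November 2026.

### New results

**Theorem 1.** *Let $\gamma>9/8$. Let $0\le\rho_0\in L^\gamma(\Omega)$, $m_0=0$ on $\{\rho_0=0\}$, $|m_0|^2/\rho_0\in L^1(\Omega)$, and $d_0\in H^1(\Omega,\mathbb S^2)$ with $d_0^3\ge0$. Then (1.1) has a global finite energy weak solution. It satisfies $d^3\ge0$ and the stationarity identity*
$$\operatorname{div}\mathbb E(d)=(\nabla d)^T(\partial_td+u\cdot\nabla d)\quad\text{in }\mathcal D'.\tag{1.4}$$

This is the full conclusion of [LLW, Theorem 1.1], with $3/2$ replaced by $9/8$. In a bounded domain it is new even for constant $d$.

The exponent $9/8$, and the route to a fractional momentum bound through a projected determinant estimate, are due to Liu and Zhang. Their estimate concerns unforced solutions on the whole space. We prove a local estimate, which needs no boundary condition and allows an arbitrary $L^1$ force.

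The second theorem goes below $9/8$.

**Theorem 2.** *Let $1<\gamma<11/10$ and $d\equiv(0,0,1)$. Let $(\bar\rho,\bar m)$ be any smooth solution of $\partial_t\bar\rho+\operatorname{div}\bar m=0$ on $[0,\infty)\times\overline\Omega$, with $\bar\rho>0$ and with $\bar m$ compactly supported in $[0,\infty)\times\Omega$. For every large constant $e$ and every $\epsilon>0$ there is a global weak solution with data $(\bar\rho,\bar m)(0)$ such that $(\rho,m)\in C([0,\infty);L^\gamma\times L^q)$,*
$$\sup_t\big(\|\rho-\bar\rho\|_{L^\gamma}+\|m-\bar m\|_{L^q}\big)+\|u-\bar m/\bar\rho\|_{L^2H^1}\le\epsilon,$$
*and $E(t)+\int_0^tD=e$ for a.e. $t>0$. Moreover:*

*(a) The data admitting infinitely many global finite energy weak solutions, with equality in (1.3), are dense in $\{\rho_0\ge0\}\subset L^\gamma\times L^q$.*

*(b) There are finite energy weak solutions with bounded initial energies for which $(\rho,m)$ converges in $L^\gamma\times L^q$ uniformly in time, $u$ converges in $L^2H^1$, and the limit is not a solution.*

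The solutions in the first assertion have an energy jump at $t=0$; those in (a) and (b) do not. To my knowledge, (a) is the first non-uniqueness result for finite energy weak solutions of the compressible Navier–Stokes system. By (b) and Proposition 4 below, the threshold for compactness under energy bounds lies in $[11/10,\,9/8]$.

I do not remove the hemisphere condition. Nor do I prove existence with (1.3) for all data when $\gamma\le9/8$.

## 2. A local estimate for the momentum

Let $Q=(0,T)\times\Omega$ and $K_r(x)=|x|^{-2}\mathbf 1_{|x|<r}$. Convolutions in Sections 2 and 3 are in $x$.

**Proposition 3.** *Let $\gamma>9/8$ and $0<\kappa<\frac{8\gamma-9}{8\gamma+2}$. Suppose that $\rho\ge0$, $P\ge a\rho^\gamma$, and*
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P=\operatorname{div}S+f\quad\text{in }\mathcal D'(Q).\tag{2.1}$$
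*Then for $\varphi\in C_c^\infty(Q)$ and $0<r<1/2$,*
$$\|K_r*|\varphi\rho u|\|_{L^2_{t,x}}\le Cr^\kappa .\tag{2.2}$$
*The constant depends on the solution only through a bound for $\|\rho|u|^2+P\|_{L^\infty L^1}+\|S\|_{L^2(Q)}+\|f\|_{L^1(Q)}$.*

**Proof.** *Step 1: localization and projection.* Let $\zeta=\zeta_0^4$, where $\zeta_0\in C_c^\infty(Q;[0,1])$ equals $1$ on $\operatorname{supp}\varphi$. Put $\rho'=\zeta\rho$, $P'=\zeta P\ge a\rho'^\gamma$ and $S'=\zeta S$.

These functions satisfy (2.1) on $\mathbb R^{1+3}$, with a new force $f'$ bounded in $L^1$ and with the mass source $g=\rho(\partial_t\zeta+u\cdot\nabla\zeta)$. Since $\zeta_0^3\le\zeta/r+r^3$,
$$|g|\le C(\rho'/r+r^3\rho)(1+|u|).\tag{2.3}$$

For $|v|\le1$ write $F_v(x)=\int F(t,x+tv)\,dt$, and let
$$A=\big(\rho'(u-v)\otimes(u-v)+P'\mathbb I\big)_v .$$
Subtract $v$ times the mass equation from the momentum equation and integrate along the lines $x+tv$. This gives
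$$\operatorname{div}A=\operatorname{div}S'_v+(f'-vg)_v.\tag{2.4}$$
All terms are supported in a fixed ball $B$, and the last is bounded in $L^1$.

Since $\widehat{S'_v}(\xi)=\widehat{S'}(-v\cdot\xi,\xi)$,
$$\int_{|v|\le1}|\xi|\,|\widehat{S'_v}(\xi)|^2dv\le\pi\int|\widehat{S'}(\sigma,\xi)|^2d\sigma .$$
We may therefore fix $v$ with $\|S'_v\|_{\dot H^{1/2}}\le C$.

*Step 2: a determinant bound.* We use Serre's optimal transport argument [Se]. Assume $\rho'\not\equiv0$. Let $\eta=c\,e^{-\sqrt{1+|x|^2}}$ have integral one, so that $|\nabla\eta|\le\eta$. Put $\eta_r=r^{-3}\eta(\cdot/r)$ and
$$\mathcal A=A*\eta_r,\qquad h=(\det\mathcal A)^{1/2},\qquad I=\int h.$$
The function $h$ is positive and decays exponentially.

By [Br, Mc] there is a convex $\psi$ whose gradient pushes $h/I$ to the uniform probability measure on $B_1$. Thus $|\nabla\psi|\le1$, and the a.e. defined Hessian satisfies $\det\nabla^2\psi=|B_1|h/I$.

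The arithmetic–geometric mean inequality gives $\mathcal A:\nabla^2\psi\ge3h(|B_1|/I)^{1/3}$. The singular part of the distributional Hessian is nonnegative. Hence
$$I^{2/3}\le\int A:\nabla\Phi,\qquad\Phi=\chi\,(\eta_r*\nabla\psi),$$
where $\chi$ is a fixed cutoff equal to $1$ near $B$.

We have $|\Phi|\le1$ and $|\nabla\Phi|\le C/r$. Also $\|\nabla\Phi\|_{L^1}\le C$, because the Hessian of $\eta_r*\psi$ is bounded by its trace. Therefore
$$\|\Phi\|^2_{\dot H^{1/2}}=c\int\frac{\|\Phi(\cdot+y)-\Phi\|_{L^2}^2}{|y|^4}dy\le C\int\frac{\min(1,|y|)\min(1,|y|/r)}{|y|^4}dy\le C\log\frac1r.$$
Testing (2.4) with $\Phi$ yields $I\le C\log(1/r)$.

*Step 3: an estimate on each line.* Define
$$\varrho(t,x)=(\rho'*\eta_r)(t,x+tv),\qquad e(t,x)=\big((\rho'|u-v|^2+3P')*\eta_r\big)(t,x+tv),$$
$$\alpha(x)=\int e\,dt,\qquad\beta(x)=\int\varrho^\gamma dt,\qquad k(x)=\sup_t\varrho .$$
Then $\operatorname{tr}\mathcal A=\alpha$, and Jensen's inequality gives $\mathcal A\ge a\beta\,\mathbb I$. Thus $\alpha^{1/2}\beta\le Ch$. We also have $3a\varrho^\gamma\le e\le Cr^{-3}$ and $\iint e\le C$.

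The mass equation, (2.3) and Cauchy–Schwarz give
$$|\partial_t\varrho|\le Cr^{-1}(\sqrt{\varrho e}+\varrho)+C.$$
Where $\varrho\ge1$, the right side is at most $Cr^{-1}\sqrt{\varrho e}$. Since $\varrho$ vanishes for small $t$, at points with $k(x)\ge2$ we obtain
$$k^{(\gamma+1)/2}\le C\int_{\{\varrho\ge1\}}\varrho^{(\gamma-1)/2}|\partial_t\varrho|\,dt\le Cr^{-1}(\alpha\beta)^{1/2}.$$
At such points Hölder's inequality gives
$$\int e\varrho^{\gamma+1/4}dt\le Cr^{-9/4}k^{(\gamma+1)/4}\int e^{1/4}\varrho^{3\gamma/4}dt\le Cr^{-11/4}\alpha^{1/2}\beta .$$
Where $k<2$, the left side is at most $C\alpha$.

Integrating in $x$ gives $\iint e\varrho^{\gamma+1/4}\le Cr^{-11/4}\log(1/r)$. By Hölder's inequality with weight $e$,
$$\iint e\varrho\le Cr^{-11/(4\gamma+1)}\log(1/r)\le Cr^{2\kappa-2}.$$

Finally, at $(t,x+tv)$ we have
$$(|\rho'u|*\eta_r)^2\le2\varrho e+2\varrho^2\le C(\varrho e+\varrho).$$
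Hence $\||\rho'u|*\eta_r\|_{L^2}\le Cr^{\kappa-1}$. Since $K_r\le C\sum_{j\ge0}2^{-j}r\,\eta_{2^{-j}r}$, summation gives (2.2). ∎

## 3. Compactness

**Proposition 4.** *Let $\gamma>9/8$, $\beta\ge\gamma$ and $0\le\delta_n\to0$. Let $(\rho_n,u_n)$ be renormalized solutions of (2.1) with $S=\mathbb S(u_n)$, pressure $P_n=a\rho_n^\gamma+\delta_n\rho_n^\beta$, and force $f_n$. Assume that*
$$\|\rho_n|u_n|^2+P_n\|_{L^\infty L^1}+\|u_n\|_{L^2H^1_0}+\|f_n\|_{L^2L^1}\le C,$$
*that $f_n\to f$ in $\mathcal D'(Q)$, and that $\rho_n(0)$ converges in $L^\gamma$.*

*Then, along a subsequence, $(\rho_n,m_n)\to(\rho,\rho u)$ in $C_{\rm weak}([0,T];L^\gamma\times L^q)$ and $u_n\rightharpoonup u$ in $L^2H^1_0$. The limit is a renormalized solution of (2.1) with stress $\mathbb S(u)$, pressure $a\rho^\gamma$ and force $f$.*

**Proof.** The bounds and the equations give limits $\rho,m,u$ in the stated topologies. Bars will denote weak limits. Let $T_k$ be the usual smooth concave truncation, equal to $z$ on $[0,k]$ and to $2k$ on $[3k,\infty)$.

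*Step 1: the inertial terms.* By (1.2), $T_k(\rho_n)\to\overline{T_k}$ in $L^2H^{-1}$. Hence $T_k(\rho_n)u_n\rightharpoonup\overline{T_k}\,u$. Moreover,
$$\|\rho_n-T_k(\rho_n)\|_{L^1}\le Ck^{1-\gamma},\qquad\|(\rho_n-T_k(\rho_n))u_n\|_{L^1}\le Ck^{(1-\gamma)/2}.$$
Thus $\overline{T_k}\to\rho$ in $L^1$, and $m=\rho u$.

Let $\omega$ be a radial mollifier supported in $B_1$, and write $F^r=F*\omega_r$. Recall the pointwise inequality
$$r^{-3}\int_{B_r(x)}|u(x)-u(y)|\,dy\le C\,(K_r*|\nabla u|)(x).\tag{3.1}$$
Together with (2.2), it gives $\iint|\varphi m_n||u_n-u_n^r|\le Cr^\kappa$. The same bound holds for $(m,u)$, because $|m|\le\overline{|m|}$.

For fixed $r$, $(\varphi m_n)^r$ converges strongly in $L^2$. It follows that $m_n\otimes u_n\to m\otimes u$ in $\mathcal D'(Q)$.

*Step 2: a quantitative effective flux estimate.* Put $\nu=2\mu+\lambda$ and $G_n=P_n-\nu\operatorname{div}u_n$. For bounded $b$ as in (1.2), we claim that
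$$\Big|\iint\varphi\,G_n\big(b(\rho_n)-b(\rho_n)^r\big)\Big|\le C\big(\|b\|_\infty+\|zb'\|_\infty\big)r^\kappa .\tag{3.2}$$

Drop the index $n$ and normalize $\|b\|_\infty+\|zb'\|_\infty=1$. By Newton's theorem, $\omega_{r/2}-\omega_r=\Delta N$ with $N\in C_c^\infty(B_r)$, $|\nabla N|\le Cr^{-2}$ and $|\nabla^2N|\le Cr^{-3}$.

Let $\phi=\nabla N*b(\rho)$. Then $|\phi|\le Cr$ and $\operatorname{div}\phi=b(\rho)^{r/2}-b(\rho)^r$. By (1.2),
$$(\partial_t+u\cdot\nabla)\phi=\int\nabla^2N(x-y)\big(u(x)-u(y)\big)b(\rho(y))\,dy+\nabla N*\big((b-\rho b')\operatorname{div}u\big).$$
By (3.1), this is bounded by $CK_r*|\nabla u|$.

The field $\phi$ is smooth in $x$ and $\partial_t\phi\in L^2L^\infty$. So $\varphi\phi$ is an admissible test function in the momentum equation. The force term and the terms containing derivatives of $\varphi$ are $O(r)$. Since $\nabla\phi$ is symmetric, integration by parts gives
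$$\iint\varphi\,\mathbb S(u):\nabla\phi=\nu\iint\varphi\operatorname{div}u\operatorname{div}\phi+O(r).$$
Consequently, by (2.2),
$$\Big|\iint\varphi G\operatorname{div}\phi\Big|\le Cr+C\iint|\varphi m|\,(K_r*|\nabla u|)\le Cr^\kappa.$$
Summing over the scales $2^{-j}r$ proves (3.2).

*Step 3: the pressure.* In (3.2) take $\varphi\ge0$ and $b(z)=b_1(z/k)$, where $b_1$ increases from $0$ to $1$ on $[1/2,1]$. Then $b(\rho_n)^r\le Cr^{-3}/k$ and $\|b(\rho_n)\|_{L^2}\le Ck^{-1/2}$. Hence
$$\iint_{\{\rho_n\ge k\}}\varphi P_n\le C\big(r^\kappa+r^{-3}k^{-1}+k^{-1/2}\big).$$
So $P_n$ is locally equi-integrable, and $\delta_n\rho_n^\beta\to0$ in $L^1_{\rm loc}(Q)$.

Next take $b=T_k$. For fixed $r$, the functions $T_k(\rho_n)^r$ converge uniformly. Letting $n\to\infty$ and then $r\to0$ gives
$$a\big(\overline{\rho^\gamma T_k}-\overline{\rho^\gamma}\;\overline{T_k}\big)=\nu\big(\overline{T_k\operatorname{div}u}-\overline{T_k}\operatorname{div}u\big)\quad\text{a.e. in }Q.\tag{3.3}$$

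*Step 4: strong convergence of the density.* This is the argument of [FNP], which needs only $\gamma>1$. For $y,z\ge0$,
$$|T_k(y)-T_k(z)|^{\gamma+1}\le(y^\gamma-z^\gamma)(T_k(y)-T_k(z)).$$
Also $\overline{\rho^\gamma}\ge\rho^\gamma$ and $\overline{T_k}\le T_k(\rho)$. So the left side of (3.3) dominates $a$ times the weak limit of $|T_k(\rho_n)-T_k(\rho)|^{\gamma+1}$.

The integral of the right side is at most $C\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^2}$. Hence
$$\sup_k\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^{\gamma+1}(Q)}<\infty .\tag{3.4}$$
By interpolation, $T_k(\rho)-\overline{T_k}\to0$ in $L^2(Q)$ as $k\to\infty$.

The bounded function $\overline{T_k}$ solves the continuity equation with source $g_k=\overline{(T_k-\rho T_k')\operatorname{div}u}$. By the DiPerna–Lions commutator lemma [DL], it satisfies (1.2) with the extra term $b'(\overline{T_k})g_k$. If $b'=0$ on $[M,\infty)$, then
$$\|b'(\overline{T_k})g_k\|_{L^1}\le C\limsup_n\|T_k(\rho_n)\mathbf 1_{\rho_n\ge k}\|_{L^2(\{\overline{T_k}\le M\})}.$$
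On this set the last function is $O(k^{1-\gamma})$ in $L^1$, and it is bounded in $L^{\gamma+1}$ by (3.4). The extra term therefore tends to zero as $k\to\infty$, so $(\rho,u)$ is renormalized.

By approximation, (1.2) applies to $L_k(z)=z\int_1^zT_k(s)s^{-2}ds$, for which $zL_k'-L_k=T_k$. Integrate in space and time, and use that (3.3) is nonnegative:
$$\limsup_n\iint_Q\big(L_k(\rho_n)-L_k(\rho)\big)\le T\iint_Q|T_k(\rho)-\overline{T_k}|\,|\operatorname{div}u| .$$
Let $k\to\infty$, using $|z\log z-L_k(z)|\le z\log z\,\mathbf 1_{z\ge k}$. We obtain
$$\limsup_n\iint\rho_n\log\rho_n\le\iint\rho\log\rho.$$
Strict convexity gives $\rho_n\to\rho$ in measure. By Step 3, $P_n\to a\rho^\gamma$ in $L^1_{\rm loc}(Q)$. ∎

## 4. Proof of Theorem 1

Put
$$F_\varepsilon(d)=\frac{(1-|d|^2)^2}{4\varepsilon^2},\qquad\tau_\varepsilon(d)=\Delta d+\frac{(1-|d|^2)d}{\varepsilon^2}.$$
We use two known ingredients.

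**(A) The standard approximation** ([FNP, §§2–3], [WY, §§4–5], [LLW, §§2, 4]). Fix $\varepsilon,\delta,T>0$ and $\beta>\max(\gamma,8)$. Take smooth data with $\rho_0>0$ constant near $\partial\Omega$, $u_0\in C_c^\infty(\Omega)$, $|d_0|\le1$ and $d_0^3\ge0$. Then there is a renormalized solution of (2.1) on $(0,T)$, with our initial and boundary conditions, in which
$$P=a\rho^\gamma+\delta\rho^\beta,\qquad S=\mathbb S(u),\qquad\partial_td+u\cdot\nabla d=\tau_\varepsilon(d),$$
$$f=-(\nabla d)^T\tau_\varepsilon(d)=-\operatorname{div}\big(\mathbb E(d)-F_\varepsilon(d)\mathbb I\big).\tag{4.1}$$
It satisfies $d\in L^2H^2$, $|d|\le1$ and $d^3\ge0$. It satisfies (1.3) with $\delta\rho^\beta/(\beta-1)+F_\varepsilon(d)$ added to the energy density, and with $\tau_\varepsilon(d)$ in $D$.

This is the output of the Galerkin and vanishing artificial viscosity limits at fixed $\delta$. The cited papers assume $\gamma>3/2$ throughout, but these two limits need only $\gamma>1$, for the following reasons.

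- The restriction enters through the bounds $\rho\in L^\infty L^\gamma$ and $\rho u\in L^\infty L^{2\gamma/(\gamma+1)}$. At fixed $\delta$ these hold with $\beta$ in place of $\gamma$. The required conditions become $2\beta/(\beta+1)>6/5$ and $\beta>6\beta/(2\beta-3)$, and both hold.
- Of the term $a\rho^\gamma$ one uses only that it is increasing and at most $C(1+\rho^\beta)$.
- The estimates for $d$ do not involve $\gamma$.

The same observation is used in [HPZ, LZ].

**(B) The Lin–Wang compactness theorem** ([LW]; see [LLW, Theorem 3.1]). Suppose that $\varepsilon_i\to0$, $|d_i|\le1$, $d_i^3\ge0$, and that
$$\int_\Omega\big(|\nabla d_i|^2+F_{\varepsilon_i}(d_i)+|\tau_{\varepsilon_i}(d_i)|^2\big)$$
is bounded. Then a subsequence converges strongly in $H^1_{\rm loc}(\Omega)$, and $F_{\varepsilon_i}(d_i)\to0$ in $L^1_{\rm loc}(\Omega)$.

**Passage to the limit.** Choose smooth data as in (A) such that
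$$\rho_{0n}\to\rho_0\text{ in }L^\gamma,\qquad\sqrt{\rho_{0n}}\,u_{0n}\to m_0/\sqrt{\rho_0}\text{ in }L^2,\qquad d_{0n}\to d_0\text{ in }H^1.$$
For $d_{0n}$, use reflection and mollification. Let $\delta_n\to0$ so fast, and $\varepsilon_n\to0$ so slowly, that the initial energies converge to $E(0)$.

Let $(\rho_n,u_n,d_n)$ be the solutions from (A) on $(0,n)$, and write $\tau_n=\tau_{\varepsilon_n}(d_n)$. We work on a fixed $(0,T)$ and use a diagonal subsequence.

The sequence $d_n$ is bounded in $L^\infty H^1$, and $\partial_td_n$ is bounded in $L^2L^{3/2}$. So $d_n\to d$ in $C([0,T];L^2)$. The limit has $|d|=1$, $d^3\ge0$, and the required initial and boundary values.

Fix $\Omega'\Subset\Omega$ and $L>0$. As $n,n'\to\infty$,
$$\int_{\Omega'}\big(|\nabla d_n-\nabla d_{n'}|^2+F_{\varepsilon_n}(d_n)\big)(t)\to0$$
essentially uniformly over the times at which $\|\tau_n(t)\|_{L^2}+\|\tau_{n'}(t)\|_{L^2}\le L$. Otherwise (B), applied to two sequences of time slices with the same $L^2$ limit, would give a contradiction. The remaining times have measure at most $C/L^2$, and the energy is bounded. Hence
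$$\nabla d_n\to\nabla d\text{ in }L^2((0,T)\times\Omega'),\qquad F_{\varepsilon_n}(d_n)\to0\text{ in }L^1((0,T)\times\Omega').$$

It follows that $\tau_n\rightharpoonup\tau:=\partial_td+u\cdot\nabla d$ in $L^2(Q)$. The identity $d_n\times\tau_n=\operatorname{div}(d_n\times\nabla d_n)$ passes to the limit. Since $|d|=1$, the limit identity is equivalent to $\tau=\Delta d+|\nabla d|^2d$.

Both expressions in (4.1) also pass to the limit. This gives (1.4) and $f_n\to-\operatorname{div}\mathbb E(d)$ in $\mathcal D'$. Since $f_n$ is bounded in $L^2L^1$, Proposition 4 gives the first two equations of (1.1), the renormalized equation and the initial conditions. Finally, (1.3) follows by weak lower semicontinuity, using the convexity of $|m|^2/\rho$. ∎

## 5. Proof of Theorem 2

We use the subsolution method of De Lellis and Székelyhidi [DS]. The Reynolds stress is replaced by a small, dense and fast particle. The difficulty is that the particle's pressure must be balanced while the Reynolds stress stays *positive*. We achieve this by averaging in time along a space-filling path.

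The averaging is in the spirit of the temporal correctors of [BV]. Moving concentrated blobs appear in [BCK]. Auxiliary notation is local to this section.

### 5.1. Subsolutions

Fix a compact time interval $\mathcal I$. A *subsolution* is a smooth triple $(\rho,m,\mathbb T)$ on $\mathcal I\times\overline\Omega$, with $\rho>0$, $m|_{\partial\Omega}=0$ and $\mathbb T$ symmetric, such that
$$\partial_t\rho+\operatorname{div}m=0,\qquad\partial_tm+\operatorname{div}\mathbb T=0,\tag{5.1}$$
and such that, with $u=m/\rho$, the matrix
$$R=\mathbb T-\rho u\otimes u-a\rho^\gamma\mathbb I+\mathbb S(u)$$
is positive definite. Since $\int_\Omega\operatorname{div}u=0$, its total energy is
$$\mathcal E(t):=E(t)+\frac12\int_\Omega\operatorname{tr}R+\int_{\min\mathcal I}^tD=\int_\Omega\Big(\frac{\operatorname{tr}\mathbb T}2+\Big(\frac1{\gamma-1}-\frac32\Big)a\rho^\gamma\Big)+\int_{\min\mathcal I}^tD.\tag{5.2}$$

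**Lemma 5.** *Let $1<\gamma<11/10$. There is $c=c(\gamma)\in(0,1)$ with the following property. For every subsolution and every $\epsilon>0$ there is a subsolution $(\rho',m',\mathbb T')$, equal to the given one near $\partial(\mathcal I\times\Omega)$, such that*
$$\sup_t\big(\|\rho'-\rho\|_{L^\gamma}+\|m'-m\|_{L^q}+|\mathcal E'-\mathcal E|\big)+\|u'-u\|_{L^2H^1}\le\epsilon,\tag{5.3}$$
$$\iint\operatorname{tr}R'\le(1-c)\iint\operatorname{tr}R,\qquad\|\rho'u'\otimes u'-\rho u\otimes u\|_{L^1}\le c^{-1}\iint\operatorname{tr}R .\tag{5.4}$$

**Proof.** Steps 1–3 construct a compactly supported solution of (5.1) in the variables $(t,y)\in J\times B_4$, for a given open interval $J$. Steps 4–6 add affine copies of it to the subsolution.

Fix an integer $n\ge23$ with $n(11-10\gamma)\ge6$, and put $\delta=1/(20n+28)$. Let $K$ be a large absolute constant, and let $\Lambda\to\infty$. Constants $C$ do not depend on $\Lambda$. Define
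$$\ell_k=(K\Lambda)^{-k},\qquad w=\ell_n,\qquad\tau=w^{1/2}\Lambda^{-2},\qquad\tau_k=\tau\ell_k^3,$$
$$U=\frac1{\tau w^2}=\Lambda^2w^{-5/2},\qquad M=U^{-2},\qquad r=M\Lambda^{-3}.$$
The particle will have speed of order $U$, mass $M$ and radius $r$. For large $\Lambda$,
$$M^\gamma r^{2-3\gamma}\le\frac1{\Lambda w},\qquad\Lambda^3wU^{1/3}=o(1),\qquad(M/r^3)^\delta\le\Lambda,\qquad(r/w)^\delta\ge\Lambda^{-1/4}.\tag{5.5}$$
Indeed, the first two quantities equal $w^{10-10\gamma}\Lambda^{17\gamma-14}$ and $\Lambda^{11/3}w^{1/6}$, while $M/r^3=\Lambda^{17}w^{-10}$ and $r/w=w^4\Lambda^{-7}$.

*Step 1: the path.* Let $Z$ be the mollification of $\operatorname{dist}(\cdot,\mathbb Z)$ at scale $1/\Lambda$. In $\mathbb C\times\mathbb R=\mathbb R^3$ put
$$\Gamma(t)=\big((1+Z(\Lambda t))e^{2\pi i\Lambda^2t},\,Z(t)\big).$$
Then $|\Gamma|\le2$, $|\Gamma'|\le C\Lambda^2$ and $|\Gamma''|\le C\Lambda^4$. The curve has the following equidistribution property.

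> If $|h'|\le1/2$, then in any time interval of length $2$, the curve $\Gamma+h$ spends time at most $C\Lambda^{-3}$ in any ball of radius $1/\Lambda$.

To see this, note that the third coordinate confines $t$ to $O(1)$ intervals of length $O(1/\Lambda)$. On each of them $h$ is constant up to $O(1/\Lambda)$. The horizontal modulus of $\Gamma$ then confines $t$ to $O(1)$ intervals of length $O(\Lambda^{-2})$. Its argument confines $t$ to $O(1)$ intervals of length $O(\Lambda^{-3})$.

Set $X_0=0$, $X_{k+1}(t)=X_k(t)+\ell_k\Gamma(t/\tau_k)$, and $X=X_n$. If $K$ is large, then
$$|\dot X_k|\le\frac{\ell_k}{2\tau_k},\qquad|\dot X|\le U,\qquad M|\ddot X|\le\frac C{\Lambda w}.\tag{5.6}$$
The last summand of $X$ determines $\dot X$ up to $O(U/\Lambda)$. So on any fixed interval, for large $\Lambda$, the mean of $M|\dot X\cdot e_1|^2$ is at least a positive absolute constant.

*Step 2: averaging in time.* Fix intervals $J_{n+1}\Subset\dots\Subset J_0\Subset J_{-1}=J$ with $|J_{n+1}|\ge|J|/2$. Fix cutoffs $\chi_k\in C_c^\infty(J_{k-1})$ equal to $1$ on $J_k$, and $\xi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. For $0\le k\le n$ let
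$$V_k=\{t\in J_k,\ |y-X_k(t)|\le3\ell_k\},\qquad b_k=N_k\chi_k(t)\,\ell_k^{-3}\,\xi\Big(\frac{y-X_k(t)}{3\ell_k}\Big),$$
with constants $N_k$ chosen below.

Let $\vartheta$ be an even mollifier supported in $[-1,1]$. Let $\kappa$ be the Lipschitz function supported in $[-1,1]$ whose second derivative is the Dirac mass minus $\vartheta$. For $1\le k\le n$ define
$$\Pi_k(t,y)=\tau_{k-1}\int\kappa\Big(\frac{t-t'}{\tau_{k-1}}\Big)b_k(t',y)\,dt'.$$
Then $\partial_t^2\Pi_k=b_k-\bar b_k$, where $\bar b_k$ is the time mollification of $b_k$ at scale $\tau_{k-1}$. The triple $(\Delta\Pi_k,\,-\nabla\partial_t\Pi_k,\,\partial_t^2\Pi_k\,\mathbb I)$ solves (5.1).

By (5.6), $\Pi_k$ and $\bar b_k$ are supported in $V_{k-1}$. Apply the equidistribution property with $h(t)=X_{k-1}(\tau_{k-1}t)/\ell_{k-1}$. It shows that, for fixed $y$, $b_k(t',y)$ is nonzero on at most a fraction $C\Lambda^{-3}$ of the window $|t'-t|\le\tau_{k-1}$. Hence, for $i\le3$,
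$$\bar b_k\le C_0N_k\ell_{k-1}^{-3},\qquad|\nabla^i\partial_t\Pi_k|\le C\tau\ell_k^{-i},\qquad|\nabla^i\Pi_k|\le C\tau\tau_{k-1}\ell_k^{-i},\tag{5.7}$$
where $C_0$ is absolute.

Fix a radial mollifier $g$ supported in $B_1$ with $|\nabla g|\le Cg^{1-\delta}$; a normalized high power of a bump function will do. Put $N_n=1+\|g\|_\infty$ and $N_{k-1}=C_0N_k+1$. Then $N_0$ depends only on $\gamma$, and $b_{k-1}-\bar b_k\ge\ell_{k-1}^{-3}\mathbf 1_{V_{k-1}}$. Summing,
$$\sum_{k=1}^n(b_k-\bar b_k)\ge\|g\|_\infty w^{-3}\mathbf 1_{V_n}+\sum_{k=0}^n\ell_k^{-3}\mathbf 1_{V_k}-N_0.\tag{5.8}$$

*Step 3: the particle.* Choose a smooth radius $s(t)\in[r,w]$ on $J_{n+1}$. It equals $w$ near the endpoints, and equals $r$ at distance more than $\Lambda w/U$ from them. We can arrange $|\dot s|\le CU/\Lambda$ and $M|\ddot s|\le C/(\Lambda^2w)$.

With $z=y-X(t)$ and $g_s=s^{-3}g(\cdot/s)$, put
$$\rho_p=Mg_s(z),\qquad v=\dot X+\dot sz/s,\qquad\rho_h=Mg_w(z).$$
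Here $\rho_p$ is the particle, and $\rho_h$ is the mass removed from the background. They cancel near $\partial J_{n+1}$, and we set both to zero outside $J_{n+1}$.

The difference satisfies the continuity equation with flux $\rho_pv-\rho_h\dot X$, and
$$\partial_t(\rho_pv-\rho_h\dot X)+\operatorname{div}(\rho_pv\otimes v-\rho_h\dot X\otimes\dot X)=M\ddot X(g_s-g_w)+M\ddot s\,g_s\,z/s .$$
Write $g_s-g_w=\Delta\phi$ and $g_sz/s=\nabla\pi$, with radial $\phi$ and $\pi$ supported in $B_w$. Then $|\nabla\phi|+|\pi|\le C(s+|z|)^{-2}$. The right side above equals $\operatorname{div}\mathbb F$, where
$$\mathbb F=M\big(\ddot X\otimes\nabla\phi+\nabla\phi\otimes\ddot X-(\ddot X\cdot\nabla\phi)\mathbb I+\ddot s\,\pi\,\mathbb I\big),\qquad|\mathbb F|\le\frac{C\,\mathbf 1_{|z|\le w}}{\Lambda w(s+|z|)^2}.$$

To confine the particle we use the divergence-free tensor
$$\mathbb G=\Lambda^{-1/2}w^{-1-\delta}\chi_{n+1}(t)\,(\Delta\Psi\,\mathbb I-\nabla^2\Psi),\qquad\Psi=\xi(z/w)(r^2+|z|^2)^{\delta/2}.$$
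For $|z|\le w$, the eigenvalues of $\Delta\Psi\,\mathbb I-\nabla^2\Psi$ are $2\Psi'/|z|$ and $\Psi''+\Psi'/|z|$, where primes denote radial derivatives. Both are at least $\delta^2(r^2+|z|^2)^{\delta/2-1}$. For $|z|>w$ we have $|\mathbb G|\le C\Lambda^{-1/2}w^{-3}\mathbf 1_{V_n}$.

Now define
$$\sigma=\rho_p-\rho_h+\sum_k\Delta\Pi_k,\qquad j=\rho_pv-\rho_h\dot X-\sum_k\nabla\partial_t\Pi_k,$$
$$\Sigma=\rho_pv\otimes v-\rho_h\dot X\otimes\dot X-\mathbb F+\mathbb G+\sum_k(b_k-\bar b_k)\mathbb I .$$
This is a smooth solution of (5.1) supported in $V_0$. Put
$$H=\sum_{k=0}^n\ell_k^{-3}\mathbf 1_{V_k}+\frac{\delta^2\Lambda^{-3/4}}{w(r^2+|z|^2)}\mathbf 1_{\{t\in J_{n+1},\,|z|\le w\}} .$$
We have $\rho_h|\dot X|^2\le\|g\|_\infty w^{-3}\mathbf 1_{V_n}$ and $|\mathbb F|\le C\Lambda^{-1/4}H$. So (5.5), (5.8) and the bounds for $\mathbb G$ give, for large $\Lambda$,
$$\Sigma\ge\rho_pv\otimes v+\big(\tfrac12H-N_0\big)\mathbb I.\tag{5.9}$$

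Moreover,
$$\sup_t\Big|\int\Sigma\,dy\Big|\to0.\tag{5.10}$$
Indeed, the first two terms together contribute $O(M\dot s^2)$, the term $\mathbb F$ contributes $O(1/\Lambda)$, and $\mathbb G$ contributes zero. The integral of $b_k-\bar b_k$ is a constant times the difference between $\chi_k$ and its mollification.

*Step 4: insertion.* Cover most of $\mathcal I\times\Omega$ by small disjoint boxes, on each of which $R_0\le R\le2R_0$ for some constant positive definite $R_0$. Pack half of each spatial cube with small ellipsoids of the shape of $R_0^{1/2}B_1$.

This gives finitely many disjoint cylinders $\mathcal C=J\times(x_0+AB_4)$, independent of $\Lambda$, such that
$$\frac15\iint\operatorname{tr}R\le\sum_{\mathcal C}|\mathcal C|\operatorname{tr}R_0\le\iint\operatorname{tr}R.\tag{5.11}$$
We choose $A$ with orthogonal columns, the first being the longest, and $h>0$ such that $hN_0AA^T=R_0/2$. In each cylinder, add
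$$h\,(\sigma,\,Aj,\,A\Sigma A^T)\big(t,A^{-1}(x-x_0)\big)$$
to $(\rho,m,\mathbb T)$. The resulting triple $(\rho',m',\mathbb T')$ solves (5.1).

*Step 5: the nonlinear errors.* The fixed $A$ and $h$ affect only the constants in this step, so we suppress them. Put
$$\tilde\rho=\rho'-\rho_p,\qquad\tilde u=(m'-\rho_pv)/\tilde\rho.$$
By (5.7) and $M=\tau^2w^4$, we have $\|\tilde\rho-\rho\|_{C^1_x}\le C\tau^2\Lambda^3\to0$. In particular $\rho'\ge\tilde\rho>0$. The same bounds give
$$|\tilde\rho-\rho|+|\tilde u-u|+|\tilde u-u|^2+|\nabla(\tilde u-u)|\le CY,\qquad Y=\sum_{k=1}^n\tau\ell_k^{-2}\mathbf 1_{V_{k-1}}.$$
Here $Y\le Cw^{1/2}H$ and $\int Y^2dy\le C\tau^2\Lambda^3/w=C/\Lambda$.

By (5.5),
$$\rho_p+\rho_p^\gamma\le\frac{C\,\mathbf 1_{|z|\le s}}{\Lambda ws^2}\le C\Lambda^{-1/4}H,\qquad\int\rho_p^\gamma\,dy\le\frac C\Lambda .$$
Since $\int\rho_p|v|^2dy\le C$, Hölder's inequality also gives $\sup_t\|\rho_pv\|_{L^q}\to0$.

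Next, $u'-\tilde u=\theta(v-\tilde u)$ with $\theta=\rho_p/\rho'$. From $|\nabla g|\le Cg^{1-\delta}$ and (5.5),
$$\theta+s|\nabla\theta|\le C\Lambda\min(1,M/s^3).$$
On the particle, $|v-\tilde u|+s|\nabla(v-\tilde u)|\le CU$. Therefore
$$|\nabla(u'-\tilde u)|\le CY',\qquad Y'=\Lambda Us^{-1}\min(1,M/s^3)\mathbf 1_{|z|\le s}.$$
We have $s^2Y'\le\Lambda U^{1/3}\le1/(\Lambda w)$, so $Y'\le C\Lambda^{-1/4}H$.

When $s=r$, we have $\int Y'^2dy\le C\Lambda^2U^2r=C/\Lambda$. At the other times in $J_{n+1}$, this integral is at most $C\Lambda^2U^{4/3}$, and those times have measure at most $2\Lambda w/U$. Hence $\iint Y'^2\to0$ by (5.5).

Together with (5.2) and (5.10), these bounds prove (5.3) for large $\Lambda$.

*Step 6: positivity and decrease.* We use the identity
$$\rho'u'\otimes u'=\tilde\rho\tilde u\otimes\tilde u+\rho_pv\otimes v-\tilde\rho\,\theta\,(v-\tilde u)\otimes(v-\tilde u).\tag{5.12}$$
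The term $\rho_pv\otimes v$ is supplied by (5.9), and the last term only increases $R'$. By Step 5, all other changes in the convective term, the pressure and the viscous stress are $o(1)H$. Restoring $A$ and $h$, we find in each cylinder
$$R'\ge R-\tfrac12R_0+H\big(\tfrac12hAA^T-o(1)\mathbb I\big)>0 .$$

The spatial integral of the last term in (5.12) is $O(U^2r^3)$ when $s=r$, and is bounded at all times. So, up to $o(1)$ in $L^1_{t,x}$, the convective tensor changes by the particle's own tensor. The integral of its trace over $\mathcal C$ is
$$h|\det A|\int_{J_{n+1}}M|A\dot X|^2dt+o(1).$$
By Step 1 and the choice of $A$ and $h$, this is comparable to $|\mathcal C|\operatorname{tr}R_0$, with constants depending only on $\gamma$.

By (5.2) and (5.3), $\iint\operatorname{tr}R$ decreases by the sum of these amounts, up to $o(1)$. Now (5.11) gives (5.4). ∎

### 5.2. Iteration

Let a subsolution on $\mathcal I$, a constant $e>\max\mathcal E$, and $\epsilon>0$ be given. Suppose that the $i$-th subsolution has $\mathcal E_i<e$. Choose
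$$0<\epsilon_i<\min\big(2^{-i}\epsilon,\ \min_t(e-\mathcal E_i)\big).$$
Add $c_i(t)\mathbb I$ to $\mathbb T_i$, with $c_i>0$ chosen to make the total energy equal to $e-\epsilon_i$. Then apply Lemma 5 with tolerance $\epsilon_i/2$ to obtain the next subsolution.

For $i\ge1$ we have $c_i\le C\epsilon_{i-1}$. Thus
$$\iint\operatorname{tr}R_{i+1}\le(1-c)\iint\operatorname{tr}R_i+C2^{-i},$$
and $\sum_i\|R_i\|_{L^1}<\infty$.

By (5.3) and (5.4), $(\rho_i,m_i)$ converges in $C(\mathcal I;L^\gamma\times L^q)$, $u_i$ converges in $L^2H^1_0$, and $\rho_iu_i\otimes u_i$ converges in $L^1$. Almost everywhere convergence of a subsequence identifies all the nonlinear terms. Each smooth pair $(\rho_i,u_i)$ satisfies (1.2), so the limit does too.

The limit is therefore a weak solution on $\mathcal I$. It is within $\epsilon$ of the original subsolution, has the same $(\rho,m)$ at both endpoints, and satisfies
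$$E(t)+\int_{\min\mathcal I}^tD=e\quad\text{for a.e. }t.$$

### 5.3. Conclusion

Given $(\bar\rho,\bar m)$, let $\mathbb T$ be the diagonal matrix with entries
$$\mathbb T_{ii}=C_1-\int_{-\infty}^{x_i}\partial_t\bar m_i\,dx_i.$$
For large $C_1$ this defines a subsolution on each $[k,k+1]$, with total energy bounded uniformly in $k$.

Assume $\epsilon\le1$. Apply Section 5.2 successively on these intervals, with tolerance $2^{-k-1}\epsilon$ and with energy level $e-\int_0^kD$. The accumulated dissipation is bounded independently of $e$, so these levels are admissible when $e$ is large. The pieces match at integer times. This proves the first assertion of Theorem 2.

*Proof of (a).* Data with $\rho_0$ smooth and positive and with $m_0\in C_c^\infty(\Omega)$ are dense. For such data take $\bar m=\chi(t)m_0$, where $\chi(0)=1$ and $\chi$ has such short support that $\bar\rho$ stays positive.

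Choose a nonzero divergence-free $m_1\in C_c^\infty(\Omega)$, and $\chi_1\in C_c^\infty(1,3)$ with $\chi_1(2)=1$. Apply the construction to $\bar m+\alpha\chi_1m_1$ for $\alpha\in[0,1]$, using the same $e$ and the same solution on $[0,1]$. The resulting solutions are pairwise different at $t=2$.

Choose a small $t_0\in(0,1)$ at which $E(t_0)+\int_0^{t_0}D=e$, and take it as the initial time. The solutions now share one finite energy datum and satisfy (1.3) with equality. By continuity, this datum is as close to $(\rho_0,m_0)$ in $L^\gamma\times L^q$ as we wish.

*Proof of (b).* Take $\bar m=0$ and a time-independent $\bar\rho$ with $\nabla\bar\rho\not\equiv0$. Fix $e$, let $\epsilon\to0$, and shift the initial times as in (a). The initial energies are at most $e$. The limit is $(\bar\rho,0)$, which is not a solution because $\nabla\bar\rho^\gamma\not\equiv0$. ∎
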